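\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand\CC{\mathbb C}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\NN{\mathbb N}
\newcommand\LL{\mathbb L}
\newcommand\DD{\mathbb D}
\newcommand\kk{\Bbbk}
\newcommand\cC{\mathcal C}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\cW{\mathcal W}
\newcommand\fc{\mathfrak c}
\newcommand\fSh{\mathfrak{Sh}}
\newcommand\msh{\mu\mathit{sh}}
\newcommand\sh{\mathrm{sh}}
\newcommand\eps{\varepsilon}
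\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\mf}{mf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\ms}{ss}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Milnor fibers over the sphere spectrum]{Mirror symmetry for Berglund--H\"ubsch Milnor fibers over the sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove homological mirror symmetry for the Milnor fiber of every invertible polynomial, with coefficients in an arbitrary commutative ring spectrum. The A-side is the microsheaf category of Nadler and Shende. The B-side is a category of matrix factorizations, which we define from the monomials of the mirror potential without adding them. Over $\ZZ$ or a field, the theorem specializes to the $\ZZ$-graded conjecture of Lekili and Ueda, whose 2-periodic form was obtained conditionally by Gammage.
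\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $A=(a_{ij})$ be an $n\times n$ matrix of nonnegative integers with nonzero determinant. It determines an \emph{invertible polynomial} and its Berglund--H\"ubsch transpose \cite{BH},
\[
W=\sum_{i=1}^n\prod_{j=1}^n z_j^{a_{ij}},\qquad W^\vee=m_1+\dots+m_n,\qquad m_j=\prod_{i=1}^n x_i^{a_{ij}}.
\]
We require neither an isolated critical point nor positive weights. The Milnor fiber $V=W^{-1}(1)$ is a smooth affine variety, and the trivialization $dW$ of its normal bundle gives it a stable polarization. Put $m_0=x_0x_1\cdots x_n$, and let $\Gamma\subset\mathbb G_m^{n+1}$ be the subgroup scheme on which the characters $m_0,\dots,m_n$ agree.

\begin{conjecture}[\cite{LU1}]\label{conj:lu}
The wrapped Fukaya category of $V$ is equivalent to a category of equivariant matrix factorizations:
\[
\cW(V)\cong\mf^\Gamma(\mathbb A^{n+1},\,x_0x_1\cdots x_n+W^\vee).
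\]
\end{conjecture}

Gammage \cite[Theorem 1.8]{Gam} deduced the 2-periodic version over $\CC$ from a conjectural deformation formula for Fukaya categories. We remove that hypothesis, restore the grading, and replace $\CC$ by the sphere spectrum $\mathbb S$.

The left-hand side has a counterpart over any commutative ring spectrum $\kk$, namely the compact objects in the microsheaf category $\fSh(V;\kk)$ of \cite{NS}. The right-hand side needs a new definition, because the mirror hypersurface need not be cut out by an $\mathbb S[x_0,\dots,x_n]$-algebra. Indeed, setting all $x_i=1$ turns the cofiber of $m_0+\dots+m_n$ into the Moore spectrum $\mathbb S/(n+1)$, which is not an $E_1$-ring when $n+1$ is prime.

We therefore avoid the sum. The derived common zero locus $Z$ of the monomials $m_0,\dots,m_n$ is defined over $\kk$, and it is preserved by the full torus $\mathbb T=\mathbb G_m^{n+1}$. Let $Z_j\supset Z$ be obtained by omitting the equation $m_j$, and set
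\[
\MF_\kk(m_0,\dots,m_n)=\Coh^{\mathbb T}(Z)\big/\big\langle\text{pullbacks from }\Coh^{\mathbb T}(Z_j),\ 0\le j\le n\big\rangle .
\]
The precise definition is in \S\ref{sec:mf}. For $\kk=\ZZ$ or a field, this is the category in Conjecture~\ref{conj:lu} (Proposition \ref{prop:classical}).

\begin{theorem}\label{thm:main}
For every invertible polynomial $W$ in $n\ge1$ variables and every commutative ring spectrum $\kk$, there is a $\kk$-linear equivalence
\[
\fSh(V;\kk)\cong\Ind\MF_\kk(x_0x_1\cdots x_n,\,m_1,\dots,m_n).
\]
\end{theorem}

\begin{corollary}\label{cor:lu}
Conjecture \ref{conj:lu} holds for every invertible polynomial, as an equivalence of $\ZZ$-graded categories over $\ZZ$ or any field.
\end{corollary}

Collapsing the grading gives the conclusion of Gammage's theorem. Theorem \ref{thm:main} contains information which no discrete coefficient ring detects, as the next example shows.

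\begin{example}
For $W=z_1^2+\dots+z_4^2$ we have $V=T^*S^3$, and $\fSh(V;\mathbb S)$ is the category of modules over $\mathbb S[\Omega S^3]$. Since $\pi_3(U/O)=\ZZ/2$, there is one other stable polarization. By \cite{Jin} it gives modules over the Thom spectrum $X(2)$ on $\Omega S^3$, in which the Hopf element $\eta$ vanishes. After tensoring with $\ZZ$, both rings become a polynomial ring $\ZZ[b]$.

The two categories are nevertheless inequivalent. The first has an exact functor from its compact objects to finite spectra which takes the value $\mathbb S$. For the second, such a functor would be tensor product with a finite $X(2)$-module $M$. The structure of perfect $\mathbb F_p[b]$-modules would force $H_*(M;\mathbb F_p)$ to be one-dimensional for all $p$. Then $M$ would be a sphere on which $\eta$ vanishes, which is impossible.
\end{example}

\subsubsection*{Comparing with earlier work}
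Earlier results on Conjecture \ref{conj:lu} treat two families of Brieskorn--Pham polynomials \cite{LU1}, simple singularities \cite{LU2}, and curves \cite{Hab,CCJ}. The very affine part $V\cap(\CC^\times)^n$ is covered by \cite{GS}. Gammage states his theorem unconditionally for Brieskorn--Pham polynomials and for very affine $V$.

The general hypothesis in \cite[\S4.3]{Gam} is false as stated, since it allows a nonreduced central fiber. For $z^2:\CC\to\CC$ the monodromy exchanges the two points of the fiber, so the proposed deformation class is zero. But $\cW(\CC,z^2)$ is proper and $\cW(\CC^\times,z^2)$ is not. Our proof uses no deformation theory.

Over the sphere spectrum, the closest results are Lurie's graded matrix factorizations in one variable \cite{Lur}, which build on \cite{DK}, and the toric mirror symmetry of Bai and Hu \cite{BaiHu}. Our definition of $\MF_\kk$ is suggested by the classical relation between complete intersections and matrix factorizations \cite{AB,Isik,BW}.

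\subsubsection*{The basic calculation}
In \S\ref{sec:geom} we attach to $A$ a conic Lagrangian $\LL_A\subset\CC^n$, the symplectic cut of the Lagrangian of \cite{FLTZ}, and show that its link is a skeleton of $V$. Following Nadler's treatment of $(\CC^n,z_1\cdots z_n)$ \cite{N1}, we study it through a category $\cC_n$ of conic sheaves on $\RR^n\times\RR$. In \S\ref{sec:cut} we prove that the objects microsupported in $\LL_A$ form the category $\Ind\MF_\kk(m_1,\dots,m_n)$. This is the sheaf-theoretic form of Berglund--H\"ubsch mirror symmetry for $(\CC^n,W)$ over $\kk$.

In \S\ref{sec:hms} we apply this calculation to the polynomial $z_0(1+W)$ in one more variable. The resulting sheaves turn out to be doublings of microsheaves on the skeleton of $V$. This step is a microlocal version of the A-side Kn\"orrer periodicity of \cite{AAK,Jeffs}.

\subsubsection*{Future directions}
For nondiscrete $\kk$ our A-side is microlocal. We do not compare it with the spectral Fukaya categories of Floer homotopy theory, and we do not describe the mirror for other stable polarizations.

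\subsubsection*{Conventions}
Throughout, $\kk$ is a nonzero $E_\infty$-ring. Categories are $\kk$-linear stable $\infty$-categories, and small ones, including quotients and $\cW$, are idempotent completed. We order $\RR^N$ and $\ZZ^N$ coordinatewise, and write $\theta\ll\theta'$ if all the inequalities are strict.

\section{Geometric and categorical background}

\subsection{Microlocal sheaves}
The calculus of microsupports \cite{KS} remains valid for sheaves of $\kk$-modules; see \cite{RS,NS} and \cite[\S2]{KL1}. Microsupport conditions are stable under limits and colimits. Two further facts will be used repeatedly.

\emph{Involutivity} \cite[6.5.2, 6.5.4]{KS}. If $\MS(F)$ is locally contained in a smooth hypersurface, it is locally a union of characteristic curves of that hypersurface. In particular, no nonempty open part of $\MS(F)$ lies in a symplectic submanifold of positive codimension.

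\emph{The lens criterion} \cite[5.1.1]{KS}, \cite[\S3]{GV}. Let $\Omega$ be an open conic set of nonzero covectors. An $\Omega$-lens is the set $U_1\setminus U_0$ swept out by a compactly supported increasing isotopy $U_r$ of smoothly bounded open sets, whose outward conormals over the support of the isotopy lie in $\Omega$. Then $\MS(F)\cap\Omega=\emptyset$ if and only if $\Hom(\kk_L,F)=0$ for all sufficiently small $\Omega$-lenses $L$.

\begin{theorem}\label{thm:ns}
Let $X$ be a stably polarized Liouville domain with Whitney stratified isotropic core $\fc$.
\begin{enumerate}
\item \textup{(\cite[Theorem 1.3]{NS}, \cite{Li}, \cite[\S3.2]{LNS})} The category $\fSh(X;\kk)$ is invariant under Liouville homotopies between such domains. If $X$ is a Liouville hypersurface in a cosphere bundle, with the induced polarization, it is the category $\msh_\fc(\fc)$ of microsheaves on $\fc$.
\item \textup{(\cite[Theorem 1.4]{GPS})} If $X$ is homotopic to a Weinstein domain and $\kk$ is $\ZZ$ or a field, then the compact objects of $\fSh(X;\kk)$ form the category $\cW(X)^{op}$.
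\end{enumerate}
\end{theorem}

The next theorem is the doubling construction, which originates in \cite{Gui}.

\begin{theorem}[{\cite{NS}, \cite[Theorem 4.1]{KL1}, \cite[Theorem 3.16]{KL2}}]\label{thm:double}
Let $\fc\subset S^*M$ be a compact subanalytic Legendrian, and let $\fc_\eps$ be its pushoff under a Reeb flow. For small $\eps\neq0$ of the appropriate sign, the microlocalization
\[
\Sh_{\fc\sqcup\fc_\eps}(M)\to\msh_{\fc_\eps}(\fc_\eps)\cong\msh_\fc(\fc)
\]
has a fully faithful left adjoint, whose values are supported near the front of $\fc$.
\end{theorem}

\subsection{Persistence modules}
For a poset $P$, let $\Mod(P)$ be the category of functors from $P$ to $\kk$-modules. An order-convex subset $L$ has an indicator module $1_L$.

Let $\Sh_-(\RR^N)$ consist of the sheaves microsupported in covectors $-p\,d\theta$ with $p\ge0$. By \cite[5.2.3]{KS}, these are the sheaves for the topology of open upper sets. There is thus a sheafification functor $\Mod(\RR^N)\to\Sh_-(\RR^N)$, with stalks
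\[
(M^\sh)_\theta=\colim_{\theta'\ll\theta}M(\theta').
\]
It is a localization whose local objects are the \emph{right-continuous} modules, those with $M(\theta)=\lim_{\theta'\gg\theta}M(\theta')$. Taking stalks gives it a colimit-preserving section. The same holds on an open box. See \cite{BP}, and \cite{Va} for the use of such modules in mirror symmetry.

\subsection{Conic sheaves}\label{sec:conic}
On $\CC^N$ we use the coordinates and Liouville form
\[
z_j=\sqrt{p_j/\pi}\;e^{2\pi i\theta_j}=-\xi_j+iv_j,\qquad\lambda=\sum p_j\,d\theta_j.
\]
For a manifold $Y$, let $\cC_N(Y)$ be the category of sheaves $F$ on $Y\times\RR^N_v\times\RR_t$ which are constant along the orbits of $(v,t)\mapsto(cv,c^2t)$, $c>0$, and which satisfy Tamarkin's condition $F*\kk_{\{t\ge0\}}\cong F$. Such sheaves have $\tau\ge0$ on their microsupport, where $(\xi,\tau)$ is dual to $(v,t)$. Equivalently, $\cC_N(Y)$ is the quotient of all such conic sheaves by those microsupported in $\tau\le0$. We omit $Y$ when it is a point, so that $\cC_N(Y)=\Sh(Y)\otimes\cC_N$.

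Let $\ms(F)\subset T^*Y\times\CC^N$ be the image of $\MS(F)\cap\{\tau=1\}$. No information is lost, because conicity forces $2t+v\cdot\xi=0$ there. A superscript $\mathbb K$ on $\cC_N(Y)$ imposes the condition $\ms(F)\subset\mathbb K$.

For a base coordinate $w$ with dual coordinate $\gamma$, the \emph{Legendre transform} is the integral transform with kernel $\kk_{\{t'\ge t+w\gamma\}}$. It is an equivalence on sheaves satisfying Tamarkin's condition, and it acts on microsupports at $\tau=1$ by $(w,t;\gamma)\mapsto(\gamma,t+w\gamma;-w)$ \cite{Tam,Gao}. We use it in two ways.

First, take $w=v_j$. Together with linear coordinate changes and quadratic shears of $t$, this realizes every linear symplectic map of $\CC^N$ by an autoequivalence of $\cC_N(Y)$ which moves $\ms$ by that map.

Second, on a half-space $\pm v_1\ge0$ take $w=v_1^2/2$. Then $\gamma=-\cot2\pi\theta_1$, where $\theta_1$ ranges over $U=(0,\frac12)$ or $(\frac12,1)$ respectively, and $-w\,d\gamma=-p_1\,d\theta_1$. The transform sends
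\[
\kk_{\{w\ge0,\ t+\gamma_0w\ge0\}}\longmapsto\kk_{\{\gamma>\gamma_0,\ t'\ge0\}},
\]
and it exchanges restriction to $w\ge0$ with the projector onto $\Sh_-$. So it identifies the objects of $\cC_N$ supported on the half-space with $\Sh_-(U)\otimes\cC_{N-1}$, the subcategory of $\cC_{N-1}(U)$ where the $d\theta_1$-component of $\ms$ is nonpositive. Restriction to $v_1=0$ becomes the colimit over $U$.

\section{Geometry of the Milnor fiber}\label{sec:geom}

Define linear functions $\varphi_i$, $s_i$ and $h$ by
\[
\varphi_i=\sum_ja_{ij}\theta_j,\qquad p_j=\sum_ia_{ij}s_i,\qquad h=\sum_is_i,
\]
so that $\lambda=\sum s_i\,d\varphi_i$. Let $\LL_A\subset\CC^n$ be the image of the set
\begin{equation}\label{eq:fltz}
\{(p,\theta):\text{for each $i$, either $s_i=0$, or $s_i>0$ and $\varphi_i\in\ZZ$}\}.
\end{equation}
It is a closed semialgebraic Lagrangian cone. Write $\fc=\LL_A\cap S^{2n-1}$.

\begin{theorem}\label{thm:skel}
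A Liouville domain for $(V,\lambda)$ is homotopic to a Liouville hypersurface in $S^{2n-1}$ with core $\fc$. The stable polarization of $V$ corresponds to the one induced by a constant polarization of $\CC^n$.
\end{theorem}

For very affine hypersurfaces, such statements are proved in \cite{N2,GS,Z1} by tailoring the equation as in \cite{Ab}. To control the coordinate hyperplanes, we obtain our tailoring as a limit of toric K\"ahler structures.

\begin{proof}
\emph{Step 1: K\"ahler structures.} Let $g_0=\frac12\sum(p_j\log(p_j/\pi)-p_j)$. Let $g$ be a function on $\RR^n_{\ge0}$ such that $g-g_0$ is smooth and the Hessian of $g$ along each open face is positive definite. Then $\zeta_j=\exp(\partial_jg+2\pi i\theta_j)$ are holomorphic coordinates for a complex structure on $\CC^n$ compatible with $d\lambda$ \cite{Abreu}. Put $\mathcal E_g=\sum p_j\partial_jg$ and $\Phi_g=\mathcal E_g-g$. We have
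\[
d\Phi_g+2\pi i\lambda=\sum p_j\,d\zeta_j/\zeta_j .
\]
So on $V_g=\{W(\zeta)=1\}$ the Liouville field is a positive multiple of the gradient of $\Phi_g$. Note that $V_{g_0}=V$.

Write $u_i=\prod_j\zeta_j^{a_{ij}}$. At a zero of the Liouville field, the Lagrange condition reads $p_j=c\sum_ia_{ij}u_i$ for some $c\in\CC$. Since $\sum u_i=1$ and $z\ne0$, this means
\begin{equation}\label{eq:crit}
s_i=hu_i,\qquad h\ne0.
\end{equation}
At such a point, omitting terms with $s_i=0$, we get
\begin{equation}\label{eq:entropy}
\mathcal E_g=\sum s_i\log|u_i|=\sum s_i\log|s_i|-h\log|h|\le C|p|.
\end{equation}
The constant depends only on $A$, because the expression being bounded is continuous and homogeneous of degree one in $s$.

\emph{Step 2: a degenerating family.} Choose a nondecreasing function $\kappa(p)$, smooth for $p>0$, equal to $\sqrt{p/\pi}$ near $0$ and to $1$ for $p\ge\frac12$. Choose a smooth convex function $\chi(s)$ which vanishes exactly for $s\le1$ and equals $e^s$ for large $s$. For $0<\eps\le1$ put $\chi_\eps=\chi+\eps e^s$ and
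\[
g_\eps=\sum_j\int_0^{p_j}\log\kappa+\sum_i\int_0^{s_i}\log\chi_\eps .
\]
This function is allowed in Step 1, since $\chi_\eps'>0$. For it,
\[
u_i=\chi_\eps(s_i)\prod_j\big(\kappa(p_j)e^{2\pi i\theta_j}\big)^{a_{ij}},\qquad
\mathcal E_{g_\eps}=\sum p_j\log\kappa(p_j)+\sum s_i\log\chi_\eps(s_i).
\]
For fixed $\eps$, both $\Phi_{g_\eps}$ and $\mathcal E_{g_\eps}$ grow quadratically in $p$. Along the segment from $g_0$ to $g_\eps$, therefore, $\Phi_g$ is uniformly exhausting and $\mathcal E_g$ is uniformly superlinear. By \eqref{eq:entropy} the critical points stay in a compact set. Large sublevel sets thus give a Liouville homotopy from $V$ to $V_\eps:=V_{g_\eps}$.

The critical points on $V_\eps$ are also bounded uniformly in $\eps$. Indeed, the first sum in $\mathcal E_{g_\eps}$ is bounded, and the terms with $s_i\le0$ are nonnegative. For $s_i>0$, \eqref{eq:crit} gives $\chi_\eps(s_i)\ge s_i/|h|$, so the corresponding term is at least $-|h|$. Finally, the largest $s_i$ is at least a constant times $|p|$, and when it is large its term is at least $s_i^2$. Now apply \eqref{eq:entropy}.

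As $\eps\to0$, the function $\sum u_i$ converges smoothly on compact sets to a function $W_0$. A limit of critical points satisfies $W_0=1$ and $s_i=hu_i$, where now $u_i=0$ whenever $s_i\le1$. Hence each $s_i$ is zero or greater than $1$, and $h>0$, and $u_i\ge0$. So the limit lies in the compact set
\[
\fc_0=\LL_A\cap\Big\{\sum\chi(s_i)=1\Big\},
\]
which meets each ray of $\LL_A$ once.

\emph{Step 3: the limiting flow.} For small $\delta>0$, on the region where all $s_k>-\delta$, the conditions $s_i\ge1$ and $a_{ij}>0$ imply $p_j>\frac12$. There $u_i=\chi(s_i)e^{2\pi i\varphi_i}$. Let $V_0$ be the part of $\{W_0=1\}$ in this region. It is symplectic, because $\{\re W_0,\im W_0\}=\pm2\pi\sum\chi(s_i)\chi'(s_i)\neq0$. Its Liouville field is
\[
\dot s_i=s_i-\re(cu_i),\qquad 2\pi\dot\varphi_i=\chi'(s_i)\im(ce^{2\pi i\varphi_i}),\qquad
\bar c=\frac{\sum s_i\chi'(s_i)e^{2\pi i\varphi_i}}{\sum\chi(s_i)\chi'(s_i)} .
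\]
On $\fc_0$ the number $c$ is real, and these equations show that $\fc_0$ is invariant. We claim that every forward orbit with compact closure in $V_0$ lies in $\fc_0$.

We have $\dot s_i=s_i$ whenever $s_i\le1$. So on such an orbit, eventually $s_i>1$ for $i$ in a fixed set $I$, and $s_k=0$ for $k\notin I$. As in Step 1, the functions $(u_i)_{i\in I}$ then follow the gradient flow of the strictly plurisubharmonic function
\[
\Phi_I=\sum_{i\in I}\int_2^{s_i}s\,d\log\chi(s)\qquad\text{on}\quad\Big\{\sum u_i=1\Big\}\subset(\CC^\times)^I.
\]
Since $\Phi_I\to-\infty$ as any $u_i\to0$ with $u$ bounded, the orbit stays in a compact subset of this variety. The function $\chi(s)/s$ has positive derivative for $s>1$, so by \eqref{eq:crit} the only critical point is $u_i=1/|I|$. The orbit converges to it.

On the positive real simplex, $d\Phi_I=\sum(s_i/u_i)\,du_i$, so the Hessian is negative definite there. By plurisubharmonicity it is positive definite in the imaginary directions. The simplex is invariant, so it is the local stable manifold. Hence eventually $u_i>0$ for all $i\in I$, which proves the claim.

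It follows that $\fc_0$ is a repeller \cite[II.5]{Con}. Sublevel sets of a smooth Lyapunov function \cite{Wil} give arbitrarily small Liouville domains $V_0'\subset V_0$ with core $\fc_0$.

\emph{Step 4: conclusion.} For small $\eps$, the domain $V_0'$ deforms to a Liouville domain $V_\eps'\subset V_\eps$. By Step 2 it contains every critical point in its interior, so every backward orbit in $V_\eps$ enters it. Thus $V_0'$ is homotopic to a Liouville domain for $V$.

Near $\fc_0$ the radial derivative of $\re W_0$ is positive. So $\{\re W_0=1\}$ is a contact hypersurface there, and radial projection embeds a small $V_0'$ in $S^{2n-1}$ as a Liouville hypersurface with core $\fc$. Throughout the homotopy, the normal bundle is trivialized by the differential of the defining equation. At the end this trivialization is homotopic to the one given by the radial field. This proves the assertion about polarizations.
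\end{proof}

\section{Matrix factorizations over a ring spectrum}\label{sec:mf}

In this section and the next, $A$ is any $N\times N$ matrix of nonnegative integers with nonzero determinant. We treat two ordered groups $P$, with distinguished elements $d_1,\dots,d_N$, at the same time:
\[
P=\ZZ^N,\quad d_j=Ae_j;\qquad\text{or}\qquad P=\RR^N,\quad d_j=e_j.
\]
The category $\Mod(P)$ consists of $P$-graded modules over the monoid algebra $\kk[P_{\ge0}]$. Let $m_j$ be the monomial of degree $d_j$. Through $y_j\mapsto m_j$, the category $\Mod(P)$ is tensored over $\ZZ^N$-graded $\kk[y_1,\dots,y_N]$-modules. For $k\in\ZZ^N$, write $M\langle k\rangle$ for $M$ with its support translated by $\sum k_jd_j$.

Let $K_j=\kk[y_1,\dots,y_N]/y_j$, a commutative algebra, and let $K=\bigotimes_jK_j$. A module in $\Mod(P)$ over a tensor product of some of the $K_j$ is \emph{coherent} if its underlying object is compact. Let $\Coh(P)$ be the category of coherent $K$-modules. For $P=\ZZ^N$ this is the category $\Coh^{\mathbb T}(Z)$ of the introduction.

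\begin{definition}
The category $\MF(P)$ is the quotient of $\Coh(P)$ by the objects $K_j\otimes M$, where $1\le j\le N$ and $M$ is a coherent module over $\bigotimes_{l\ne j}K_l$. For $P=\ZZ^N$ we denote it by $\MF(A)$ or $\MF_\kk(m_1,\dots,m_N)$.
\end{definition}

In one variable, the fiber of the multiplication $\kk\otimes_{\kk[y]}\kk\to\kk$ is concentrated in degree one, so it is $\kk\langle1\rangle[1]$ as a bimodule. This gives natural triangles of $K$-modules
\[
K_j\otimes M\longrightarrow M\xrightarrow{\ \beta_j\ }M\langle e_j\rangle[2].
\]
The composite $\beta_1\cdots\beta_N$ becomes invertible in $\MF(P)$. It vanishes on each object $K_j\otimes M$ in the definition, because the first map of the $j$th triangle splits for such an object. Consequently, for $M\in\Coh(P)$ and $G\in\Ind\Coh(P)$,
\begin{equation}\label{eq:tate}
\Hom_{\Ind\MF(P)}(M,G)=\colim_l\Hom\big(M\langle-l,\dots,-l\rangle[-2Nl],G\big).
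\end{equation}

For any $K$-module $M$, let $[M]\in\Ind\MF(P)$ be the image of the ind-object $\Hom(-,M)|_{\Coh(P)}$. Call a subset $T\subset P$
\begin{itemize}
\item \emph{thin} if it is order-convex and disjoint from each $T+d_j$;
\item \emph{short} if, for each $q\in P$, only finitely many $k\in\NN^N$ satisfy $q+\sum k_jd_j\in T$.
\end{itemize}
Call $I\subset\{1,\dots,N\}$ a \emph{cover} if for every $j$ there is $i\in I$ with $a_{ij}>0$. Equivalently, the coordinate subspace $\{x_i=0,\ i\in I\}$ lies in $Z$. In that case $q+\NN^{I^c}\subset\ZZ^N$ is thin for every $q$, and we write $\cO_I(q)$ for its indicator module.

\begin{lemma}\label{lem:alg}\leavevmode
\begin{enumerate}
\item On objects supported in a fixed thin set, the forgetful functor from $K$-modules to $\Mod(P)$ is an equivalence.
\item On $K$-modules supported in a fixed short set, $M\mapsto[M]$ preserves colimits.
\item The objects $\cO_I(q)$, with $I$ a cover, generate $\Coh(\ZZ^N)$.
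\item The functor $\Mod((0,1)^N)\to\Ind\MF(\RR^N)$, $M\mapsto[M]$, is an equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Both sides are modules over a category whose objects are the elements of the thin set. The morphisms are graded pieces of $K\otimes\kk[P_{\ge0}]$ or of $\kk[P_{\ge0}]$, respectively. These agree in degree $d$ unless $d\ge d_j$ for some $j$. No such $d$ is a difference of elements of a thin set.

(2) Let $M'$ be coherent, and let $M'_l$ be obtained from it by applying the functors $\fib(\beta_j^l)$ for all $j$. Then $M'=\colim M'_l$, since the support of $M'$ is bounded below. Each $M'_l$ is a compact $K$-module. The cone of $M'_l\to M'_{l+1}$ is a finite extension of shifts of the induced modules $K\otimes M'\langle k\rangle$, with $k\in\NN^N$ and $\max k_j=l$. For large $l$ these have no maps to any module supported in the given short set, because the underlying object of $M'$ is built from finitely many free modules. So on such modules $\Hom(M',-)=\Hom(M'_l,-)$, which preserves colimits.

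(3) The restriction of a $K$-module to an upper set is a submodule. On a coherent module, $x_i$ acts invertibly in degrees $q$ with $q_i$ large. So a coherent module is a finite extension of modules, each supported and constant on a set $q+\NN^{I^c}$, with perfect value. As every $m_j$ acts by zero, this value vanishes unless $I$ is a cover. Now use (1).

(4) The cube is thin and short. Its category of modules is compactly generated by the boxes $1_{[b,1)}$, where $[b,1)=\prod[b_j,1)$, and these are coherent. Let $M,M'$ be two of them. If $k_j\ge1$, then $\Hom(K_j\otimes M\langle-k\rangle,M')=0$. Indeed, resolving in the other directions as in (2) builds the source from free $K$-modules whose generators have $j$th coordinate at most $0$. So the colimit \eqref{eq:tate} is constant, and full faithfulness follows from (1) and (2).

As in (3), a coherent module is constant on the cells of a finite rectangular grid, and it vanishes on the unbounded cells. So $\Coh(\RR^N)$ is generated by half-open boxes, each contained in an integer translate of $[0,1)^N$. In $\MF(\RR^N)$ integer translations are shifts, and a box with a side $[0,1)$ is zero. A side $[0,c)$ may therefore be exchanged for $[c,1)$, up to shift. This proves generation.
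\end{proof}

\section{Mirrors to conic Lagrangians}\label{sec:cut}

\subsection{Conic sheaves as persistence modules}

\begin{lemma}\label{lem:one}\leavevmode
\begin{enumerate}
\item There is a localization $\iota:\Mod((0,1))\otimes\cC_{N-1}\to\cC_N$ whose local objects are the right-continuous functors $G:(0,1)\to\cC_{N-1}$ with $\lim G=0$. Convolution in $t$ gives an equivalence $\cC_1^{\otimes N}\cong\cC_N$.
\item Let $N=1$ and $0<b<c\le1$, and put $E_{b,c}=\iota1_{[b,c)}$. Then $X\mapsto E_{b,c}\otimes X$ identifies $\kk$-modules with the objects of $\cC_1$ microsupported on the rays at angles $b$ and $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Glue along the closed cover $\{\pm v_1\ge0\}$ and use \S\ref{sec:conic}. An object of $\cC_N$ becomes a pair of right-continuous functors, $G^+$ on $(0,\frac12)$ and $G^-$ on $(\frac12,1)$, with a common colimit $G^\infty$. Write $G(c^-)=\colim_{\theta<c}G(\theta)$, and define $\iota G$ by sheafifying
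\[
G^+(\theta)=\cofib\big(G(\theta)\to G(1^-)\big),\qquad G^-(\theta)=\cofib\big(G(\tfrac12^-)\to G(\theta)\big).
\]
With $\ell=\lim G^+$ and $G^-(\frac12)=\lim G^-$, the right adjoint is
\[
G(\theta)=\fib\big(\ell\to G^+(\theta)\big)\quad(\theta<\tfrac12),\qquad
G(\theta)=\ell\times_{G^\infty}G^-(\theta)\quad(\theta\ge\tfrac12).
\]
This $G$ is right-continuous with limit zero, and $G(1^-)=\ell$. On such functors the two constructions are mutually inverse. The formulas commute with convolution by objects in the other variables, so convolution gives $\cC_1\otimes\cC_{N-1}\cong\cC_N$.

(2) The modules $1_{[b,c)}\otimes X$ are local, so the functor is fully faithful. Put $Z_\theta=\{t\ge\frac12v^2\cot2\pi\theta\}$. For $b<\frac12<c<1$, the formulas give
\[
E_{b,\frac12}=\kk_{Z_b\cap\{v\ge0\}}[1],\quad E_{b,1}=\kk_{Z_b\cap\{v>0\}}[1],\quad
E_{\frac12,1}=\kk_{\{v=0,\,t\ge0\}},\quad E_{c,1}=\kk_{Z_c\cap\{v\le0\}}.
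\]
Moreover $E_{b,c}[-1]$ is the constant sheaf on the $C^1$ epigraph which agrees with $Z_b$ for $v\ge0$ and with $Z_c$ for $v\le0$. The remaining $E_{b,c}$ are cones between two such epigraphs that agree on a half-line. In every case, for $X\ne0$, the set $\ms(E_{b,c}\otimes X)$ is exactly the two rays.

Conversely, let $F$ be microsupported on the rays $b,c$. The corresponding local module $G$ is a step function which vanishes near $0$ and can jump only at $b$, $c$ and $\frac12$. So $F$ is an iterated extension of objects $E_{d,1}\otimes X_d$, with $X_d$ the jump at $d$. If $X_d\neq0$, the ray $d$ lies in $\ms(F)$, so $d\in\{b,c\}$. This finishes the proof if $c=1$. Otherwise $F$ is an extension of $E_{b,c}\otimes G(b)$ by $E_{c,1}\otimes G(c)$, and $G(c)=0$ because the ray at angle $0$ is absent.
\end{proof}

By Lemma \ref{lem:alg}(4), we obtain a localization compatible with exterior products,
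\[
E=\iota^{\otimes N}:\Ind\MF(\RR^N)\longrightarrow\cC_N.
\]
We abbreviate $E([M])$ to $E(M)$. Call a covector $-p\,d\theta$ on $\RR^N$ \emph{negative} if $p\gg0$. It determines the point of $(\CC^\times)^N$ with coordinates $(p,\theta)$.

\begin{lemma}\label{lem:chart}
Let $B=\prod[b_j,c_j)\subset\RR^N$ have sides shorter than $\frac12$. There are an open box $U\supset\overline B$ and a functor $F\mapsto F^U$ from $\cC_N$ to $\Sh_-(U)$ with the following properties.
\begin{enumerate}
\item A negative covector over $U$ lies in $\MS(F^U)$ if and only if the corresponding point lies in $\ms(F)$.
\item For $M$ supported in $B$, we have $\Hom(E(M),F)=\Hom(M^\sh,F^U)$ and $E(M)^U=M^\sh$.
\item For such $M$, the set $\ms(E(M))$ lies in the closed sector with angles in $\overline B$.
\end{enumerate}
The construction may also be applied to the first variable alone. It then gives $F^U\in\cC_{N-1}(U)$, satisfying the analogues of \textup{(1)} and \textup{(2)}.
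\end{lemma}

\begin{proof}
First let $N=1$. Choose a rotation $\rho$ carrying a neighborhood $U$ of $\overline B$ to $(0,\frac12)$. Let $e:\Sh_-(U)\to\cC_1$ be the inclusion of the objects supported in $v\ge0$, followed by $\rho^{-1}$. We claim that $e(M^\sh)\cong E(M)$ on $\Mod(B)$, after twisting $\rho$ by an invertible $\kk$-module.

Both functors preserve colimits and are fully faithful on the generators $1_{[\theta,c)}$, $\theta\in B$. For $E$ this follows from Lemma \ref{lem:alg}(4) on a translated interval, together with the fact that compact objects of $\Mod((0,1))$ are local. Both functors send $1_{[\theta,c)}$ to a generator of the category of objects microsupported on the rays $\theta,c$. For $E$, use Lemma \ref{lem:one}(2) and the isomorphism $1_{[\theta,c)}\cong1_{[c,\theta+1)}[1]$ in $\MF(\RR)$. After twisting, the two functors therefore take the same value $X$ on $1_B$.

For either functor, the image of $1_{[\theta,c)}\to1_B$ is the coreflection of $X$ onto the objects microsupported on the rays $\theta,c$. By full faithfulness, these coreflections span a full subcategory of the slice over $X$ which is equivalent to the poset $B^{op}$. So the two diagrams of generators are isomorphic, which proves the claim.

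In general, let $F\mapsto F^U$ be right adjoint to the tensor product of the functors $e$. It is computed by rotating, applying $\Gamma_{\{v\ge0\}}$, and taking the Legendre transform in each variable. This gives (1). The claim and the full faithfulness of $e$ give (2). Statement (3) holds for products of the objects $E_{b,c}$, and hence for their colimits. The same argument applies to one variable at a time.
\end{proof}

\subsection{The equivalence}
Define $f:\RR^N\to\ZZ^N$ by $f(\theta)=(\lfloor\varphi_1\rfloor,\dots,\lfloor\varphi_N\rfloor)$. This map is monotone, and $f(\theta+e_j)=f(\theta)+Ae_j$. So left Kan extension $f_!$ is linear over graded $\kk[y_1,\dots,y_N]$-modules. It preserves compact objects, and hence induces $f_!:\MF(\RR^N)\to\MF(A)$. Let $f^!$ be the right adjoint on ind-completions. It preserves colimits, and $f^![M]=[f^*M]$ by \eqref{eq:tate}.

\begin{theorem}\label{thm:cut}
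The functor $\Theta=E\circ f^!$ is an equivalence $\Ind\MF(A)\cong\cC_N^{\LL_A}$.
\end{theorem}

Let $\Lambda\subset T^*\RR^N$ be the set of covectors $-p\,d\theta$ with $(p,\theta)$ in \eqref{eq:fltz}. Its negative part is the closure of the strata
\[
\Lambda_{I,q}=\{s_i>0,\ \varphi_i=q_i+1\ (i\in I);\quad s_k=0,\ q_k<\varphi_k<q_k+1\ (k\notin I)\},
\]
where $I$ is a cover and $q\in\ZZ^N$. In the spirit of \cite{Z2}, we will show that $\Theta\cO_I(q)$ corepresents the microstalk along $\Lambda_{I,q}$.

Fix $I$ and $q$, and replace $\varphi$ by $\varphi-q$ in what follows. Then $f^*\cO_I(q)=1_\Sigma$ and $1_\Sigma^\sh=\kk_{\Sigma^\circ}$, where
\[
\Sigma=\{\varphi\ge0,\ \varphi_i<1\ (i\in I)\},\qquad\Sigma^\circ=\{\varphi\gg0,\ \varphi_i\le1\ (i\in I)\}.
\]
We approximate $\Sigma^\circ$ by bounded sets. On $\{\varphi\gg0\}$ put
\[
\psi=-\sum_{i\in I}\log\varphi_i+\eps\sum_{k\notin I}(2\varphi_k-\log\varphi_k).
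\]
Since $I$ is a cover, we can fix $\eps>0$ so small that $d\psi$ is negative wherever $\varphi_i<2$ for all $i\in I$. For $0<\eta<1/\log(N+1)$ put
\[
D_\eta=\Big\{\sum_{i\in I}e^{(\varphi_i-1)/\eta}\le N+1\Big\},\qquad L_{r,\eta}=\{\psi<r\}\cap D_\eta.
\]
As $\eta\to0$, the convex sets $D_\eta$ shrink by dilations to $D=\{\varphi_i\le1\ (i\in I)\}$, which lies in their interior. Each $L_{r,\eta}$ is order-convex and relatively compact in $\{\varphi\gg0,\ \varphi_i<2\ (i\in I)\}$. The function $\psi$ attains its minimum $r_0$ on $D$ only at the point $\theta^0$ where $\varphi_i=1$ for $i\in I$ and $\varphi_k=\frac12$ otherwise.

\begin{lemma}\label{lem:morse}
Let $H$ be a sheaf on an open set $T\subset\RR^N$, and suppose that the negative covectors in $\MS(H)$ lie in $\Lambda$. Then $\Hom(\kk_{L_{r,\eta}},H)$ is unchanged as $r>r_0$ increases or $\eta$ decreases, provided that $\overline L_{r,\eta}$ stays in $T$. Up to shift, it is the microstalk of $H$ at $(\theta^0,d\psi)\in\Lambda_{I,q}$.
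\end{lemma}

\begin{proof}
Let $\nu$ be the outward conormal of $D_\eta$, a strictly positive combination of the $d\varphi_i$ for $i\in I$. At a point of $\overline L_{r,\eta}$, consider a nonzero covector $c_1d\psi-c_2\nu$, where $c_1,c_2\ge0$ and $c_2=0$ off $\partial D_\eta$. It is negative, and it has $s_i>0$ for $i\in I$. If it lies in $\Lambda$, then $\varphi_i=1$ for $i\in I$, so $c_2=0$. For $k\notin I$ we then have $s_k=c_1\eps(1/\varphi_k-2)$, and \eqref{eq:fltz} forces $\varphi_k=\frac12$. So the point is $\theta^0$.

By \cite[5.4.14]{KS}, it follows that $d\psi\notin\MS(\Gamma_{D_\eta}H)$ away from $\theta^0$, and that $-\nu\notin\MS(\Gamma_{\{\psi<r\}}H)$ for $r>r_0$. The microlocal Morse lemma \cite[5.4.19]{KS} gives the first assertion. Now decrease $r$ until $L_{r,\eta}$ is empty. The only contribution is $(\Gamma_{\{\psi\ge r_0\}}H)_{\theta^0}$. This is the microstalk, because $\psi$ has a nondegenerate minimum at $\theta^0$ on $\{\varphi_i=1\ (i\in I)\}$.
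\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cut}]
\emph{Step 1: an adjunction.} Let $G\in\Ind\MF(A)$. As a module on the cube, $f^!G$ is the functor $b\mapsto\Hom(f_!1_{[b,1)},G)$. Consider a box whose $j$th side is $[b_j,b_j')$, with $b_j'$ sufficiently close to $b_j\ge0$. Then $f$ agrees at the two ends of each edge in direction $j$, so $f_!$ kills the box. Hence $f^!G$ is right-continuous in each variable. Taking $b_j=0$ shows that its limit in each variable is zero. Thus $f^!G$ is local, and
\begin{equation}\label{eq:adj}
\Hom(E(G'),\Theta G)=\Hom(f_!G',G)\qquad\text{for all }G'\in\Ind\MF(\RR^N).
\end{equation}

\emph{Step 2: microsupport.} The set $\{\varphi_i<2\ (i\in I)\}$ is short, and its intersection with each upper set $\{\theta_j\ge-l\text{ for all }j\}$ is bounded. Fix a grid of side $\frac13$. By Lemma \ref{lem:alg}(2), for $M$ supported in this short set, $E(M)$ is built by extensions and colimits from the objects $E(M|_B)$, where $B$ runs over the cells.

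Apply this to $\Theta\cO_I(q)=E(1_\Sigma)$. Given $z\in(\CC^\times)^N$, choose the grid so that the angles of $z$ lie in the interior of a cell. Since $\MS(\kk_{\Sigma^\circ})\subset\Lambda$, Lemma \ref{lem:chart} shows that $\ms(E(1_\Sigma))\subset\LL_A$ near $z$.

Any remaining points of $\ms(E(1_\Sigma))\setminus\LL_A$ lie on coordinate hyperplanes. Near such a point with the fewest vanishing coordinates, the microsupport would lie in a single hyperplane $\{z_j=0\}$. This contradicts involutivity. By Lemma \ref{lem:alg}(3), $\Theta$ therefore takes values in $\cC_N^{\LL_A}$.

\emph{Step 3: shrinking $\Sigma$.} The natural map $1_{\Sigma^\circ}\to1_{\Sigma^\circ\cap\Sigma}\to1_\Sigma$ becomes an isomorphism after sheafification. By the subdivision in Step 2 and Lemma \ref{lem:chart}(2), it also becomes an isomorphism under $E$.

The open sets $T_\delta=\{\delta<\varphi_i<1+\delta\ (i\in I)\}$ are thin and short. For each $r$, some $T_\delta$ contains $\overline L_{r,\eta}$ for all small $\eta$. Start with $L=L_{r,\eta}$, where $r-r_0>0$ and $\eta$ are so small that $L$ lies in a small box $B$ about $\theta^0$. Alternately decrease $\eta$ and increase $r$, so that each move takes place in one $T_\delta$. This gives a sequence of $K$-modules $1_L=1_{L_1}\to1_{L_2}\to\cdots$ with colimit $1_{\Sigma^\circ}$. By Lemma \ref{lem:alg}(2), $E(1_\Sigma)=\colim E(1_{L_l})$.

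Let $F\in\cC_N^{\LL_A}$. Consider the objects of $\Sh_-(\RR^N)$ whose stalks vanish outside $T_\delta$. On them, taking stalks and applying $E$ is a colimit-preserving functor. Let $H$ be the value of its right adjoint on $F$. By Lemma \ref{lem:chart} and the lens criterion, the negative covectors of $\MS(H)$ over $T_\delta$ lie in $\Lambda$. Lemma \ref{lem:morse} then applies to each move, and gives
\begin{equation}\label{eq:micro}
\Hom(\Theta\cO_I(q),F)\xrightarrow{\ \sim\ }\Hom(E(1_L),F)=\Hom(\kk_L,F^U).
\end{equation}
The right-hand side is a shift of the microstalk of $F^U$ along $\Lambda_{I,q}$.

\emph{Step 4: the map $f_![1_L]\to\cO_I(q)$ is an isomorphism.} For $M\in\Mod(\ZZ^N)$, the module $f^*M$ is right-continuous. The functor $M\mapsto(f^*M)^\sh$ is fully faithful, and its values are microsupported in $\Lambda$. Indeed, in the coordinates $\varphi$ it is the $N$-fold product of the usual description of sheaves on $\RR$ with negative microsupport over $\ZZ$. Lemma \ref{lem:morse} therefore gives $\Hom(\cO_I(q),M)=\Hom(1_L,f^*M)$. So $f_!1_L\to\cO_I(q)$ is an isomorphism of $K$-modules.

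To pass to $\Ind\MF(A)$, write $1_L$ as a filtered colimit of compact objects $M_\alpha\in\Mod(B)$. The underlying module of each $f_!M_\alpha$ is built from free modules with degrees in the finite set $f(\overline B)$. So there is a constant $C$, independent of $\alpha$, such that $x_i$ acts invertibly in degrees $q'$ with $q'_i\ge C$. Since every $m_j$ acts by zero, all $f_!M_\alpha$ are supported in the short set
\[
\{q':\text{for each $j$ there is $i$ with $a_{ij}>0$ and $q'_i<C$}\}.
\]
By Lemma \ref{lem:alg}(2), $f_![1_L]=\colim f_!M_\alpha=[f_!1_L]=\cO_I(q)$.

\emph{Step 5: conclusion.} Combining \eqref{eq:micro}, \eqref{eq:adj} and Step 4 shows that
\[
\Hom(\cO_I(q),G)\to\Hom(\Theta\cO_I(q),\Theta G)
\]
is an isomorphism for every $G$. Since $\Theta$ preserves colimits, it is fully faithful.

Let $F\in\cC_N^{\LL_A}$ be nonzero. By involutivity, $\ms(F)$ meets $(\CC^\times)^N$ and then contains the image of a whole stratum $\Lambda_{I,q}$. The microstalk there is nonzero, so $\Hom(\Theta\cO_I(q),F)\ne0$ by \eqref{eq:micro}. Hence $\Theta$ is essentially surjective.
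\end{proof}

\section{Homological mirror symmetry}\label{sec:hms}

\subsection{Passing to a cosphere bundle}
Let $S^n$ be the space of scaling orbits in $(\RR^n_v\times\RR_t)\setminus0$. Its north and south poles are the orbits $\{v=0,\ \pm t>0\}$. The complement of the poles is $S^{n-1}\times\RR_t$, and this identifies $S^{2n-1}\cap\{v\ne0\}$ with the open set $\{\tau>0\}$ of $S^*(S^{n-1}\times\RR)$.

\begin{lemma}\label{lem:darboux}
Let $Y$ be an interval, with cotangent coordinate $\sigma$. Let $\mathbb K\subset T^*Y\times\CC^n$ be a closed set, invariant under $(\sigma,z)\mapsto(c^2\sigma,cz)$ and containing $\{\sigma=0,\ z=0\}$. Suppose that $|\xi|\le C|v|$ and $|\sigma|\le C|v|^2$ on $\mathbb K$. Then $\cC_n(Y)^{\mathbb K}$ is equivalent to the category of sheaves on $Y\times S^n$ which vanish near the south pole and whose nonzero microsupport lies in the image of $\mathbb K$. The same holds when $Y$ is a point.
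\end{lemma}

\begin{proof}
Tamarkin's condition implies that compactly supported sections along each $t$-line vanish. So sections over $S^n$ agree with the stalk at the north pole, and hence with the stalk at the origin. Thus every $F\in\cC_n(Y)$ is the direct image of its restriction to $(v,t)\ne0$.

Suppose $\ms(F)\subset\mathbb K$. For $t<-C|v|^2$ the microsupport has $\tau=0$, so $F$ is constant in $t$ there, and therefore zero. A nonzero covector in $\MS(F)$ with $\tau=0$ is not a limit of covectors in $\MS(F)$ with $\tau>0$. By involutivity it would propagate to $t\ll0$, so there is no such covector. Hence $F$ restricts to a sheaf of the stated kind.

Conversely, the direct image $F$ of such a sheaf satisfies Tamarkin's condition. For $v\ne0$ this holds because $\tau\ge0$ and $F=0$ for $t\ll0$. For $v=0$ it follows from the computation of stalks above. It remains to exclude covectors at $v=t=0$ with $(\sigma,\xi)\ne0$. Near any such covector, the bounds on $\mathbb K$ give $\MS(F)\subset\{t=0\}$. If it belonged to $\MS(F)$, involutivity would let us decrease $\tau$ below zero, which is impossible.
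\end{proof}

\subsection{Kn\"orrer periodicity}
We return to the $n\times n$ matrix $A$ of the introduction and write $\LL=\LL_A$. Let $A^+$ be the exponent matrix of $z_0+z_0W$. Its columns give the monomials $m_0,\dots,m_n$.

Let $\LL_u$ be the image of $\LL$ under the rotation $\varphi_i\mapsto\varphi_i-u$, which is generated by the Hamiltonian $h$. Then $\LL_1=\LL$, and $\LL_u\cap\LL=\{0\}$ for $0<u<1$. Note also that $h>0$ on $\LL_u\setminus0$. From \eqref{eq:fltz},
\begin{equation}\label{eq:plus}
\LL_{A^+}=\{z\in\LL_{\theta_0},\ p_0=h(z)\}\ \cup\ \{z\in\LL,\ \theta_0=0,\ p_0\ge h(z)\}\ \subset\ \CC\times\CC^n.
\end{equation}

A generic linear Lagrangian meets $\LL$ only at $0$, by a dimension count. Moving it to $\{v=0\}$ by a linear symplectic map embeds a neighborhood of $\fc$ in $S^*S^n$. We use this embedding to form $\msh_\fc(\fc)$.

\begin{proposition}\label{prop:knorrer}
There is an equivalence $\cC_{n+1}^{\LL_{A^+}}\cong\msh_\fc(\fc)$.
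\end{proposition}

\begin{proof}
In $T^*(0,1)\times\CC^n$, with coordinates $(u,\sigma,z)$, put
\[
\DD=\{\sigma=0,\ z\in\LL\}\cup\{\sigma=-h(z),\ z\in\LL_u\}.
\]
Let $\cM=\cC_n((0,1))^\DD$, and let $\cM_0\subset\cM$ consist of the objects $G$ with $\Gamma((0,1),G)=0$ in $\cC_n$. We identify $\cM_0$ with both sides.

\emph{Step 1: $\cM_0\cong\msh_\fc(\fc)$.} Given $u$, move a linear Lagrangian which meets $\LL\cup\LL_u$ only at $0$ to $\{v=0\}$. Lemma \ref{lem:darboux} then applies near $u$. There $\DD$ is the movie of a contact isotopy which fixes $\fc$ and moves the disjoint link $\fc_u$ of $\LL_u$. By \cite[Proposition 3.12]{GKS}, sheaves microsupported on such a movie restrict equivalently to each slice. So for every $u$, restriction is an equivalence $\cM\cong\cC_n^{\LL\cup\LL_u}$. It identifies the constant families with $\cC_n^\LL$.

For $u$ near $0$ and for $u$ near $1$, the link $\fc_u$ is a small Reeb pushoff of $\fc$, in opposite directions. So Theorem \ref{thm:double} applies to one of them. The adjoint in that theorem takes values in sheaves vanishing near the south pole. Thus Lemma \ref{lem:darboux} gives $\cM/\cC_n^\LL\cong\msh_\fc(\fc)$.

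As $\sigma\le0$ on $\DD$, the object $\Gamma((0,1),G)$ is the limit of the slices $G_u$ as $u\to0$. It is therefore microsupported in $\LL$. So $\Gamma((0,1),-)$ is right adjoint to the inclusion $\cC_n^\LL\to\cM$, and $\cM/\cC_n^\LL\cong\cM_0$.

\emph{Step 2: $\cM_0=\cC_{n+1}^{\LL_{A^+}}$.} By Lemma \ref{lem:one}(1), objects $F\in\cC_{n+1}$ correspond to objects $G\in\cC_n((0,1))$ with $\sigma\le0$ on $\ms(G)$ and with $\Gamma((0,1),G)=0$. Apply Lemma \ref{lem:chart} to the variable $z_0$, with $B=[b,c)\subset(0,1)$. By part (2), the functors $G$ and $F^U$ have the same fiber of the map from their value at $u$ to their value at $c$, naturally in $u\in B$. So they differ on $(b,c)$ by constant families. By part (1), it follows that
\begin{equation}\label{eq:match}
\ms(G)\cap\{\sigma<0\}=\ms(F)\cap\{z_0\notin\RR_{\ge0}\}\qquad\text{under }(u,\sigma)=(\theta_0,-p_0).
\end{equation}

Suppose that $\ms(G)\subset\DD$. By \eqref{eq:match}, the set $\ms(F)\setminus\LL_{A^+}$ lies in $\{z_0\in\RR_{\ge0}\}$. By involutivity it is a union of segments in the real $z_0$-direction. If it contained a point, we could decrease $z_0$ to $0$ and slightly beyond, since by \eqref{eq:plus} this path does not meet $\LL_{A^+}$. That is a contradiction, so $\ms(F)\subset\LL_{A^+}$.

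Conversely, suppose that $\ms(F)\subset\LL_{A^+}$. By \eqref{eq:match}, we need only exclude points $(u,0,z)\in\ms(G)$ with $z\notin\LL$. The line $(0,1)\times\{(0,z)\}$ misses $\DD$, so by involutivity we may assume $u>\frac12$. Over $(\frac12,1)$, the formula for $E_{u,1}$ shows that $G$ is the Legendre transform of $\Gamma_{\{v_0\le0\}}F$ in the variable $w=v_0^2/2$.

The condition $\sigma=0$ means $w=0$. By \cite[5.4.4]{KS}, our point therefore comes from a covector of $\Gamma_{\{v_0\le0\}}F$ with $v_0=\xi_0=0$. By \cite[6.4.5]{KS}, there are points $(z_0^l,z^l)\in\ms(F)$ with $z^l\to z$, $v_0^l\to0$ and $\limsup\xi_0^l\le0$. If infinitely many lie in the second set in \eqref{eq:plus}, then $z\in\LL$. Otherwise they are bounded, and they accumulate at a point $(z_0,z)\in\LL_{A^+}$ with $z_0\in\RR_{\ge0}$. Again $z\in\LL$. Hence $\ms(G)\subset\DD$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
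Our embedding identifies $\{v\ne0\}\subset\CC^n$ with the open set $\{\tau>0\}$ of $T^*(S^{n-1}\times\RR)$, where $\tau=|v|^2$. The canonical form becomes $-\lambda$. This sign is harmless, since complex conjugation reverses $\lambda$ and preserves $\LL$ and the hypersurface $V_0$ of \S\ref{sec:geom}. The fibers of $v$ differ from the cotangent fibers by a quarter turn in the $(t,\tau)$-plane, so the two polarizations are homotopic.

Theorems \ref{thm:skel} and \ref{thm:ns}(1), Proposition \ref{prop:knorrer}, and Theorem \ref{thm:cut} now give
\[
\fSh(V;\kk)\cong\msh_\fc(\fc)\cong\cC_{n+1}^{\LL_{A^+}}\cong\Ind\MF_\kk(m_0,\dots,m_n).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lu}]
Pass to compact objects, and apply Theorem \ref{thm:ns}(2) and Proposition \ref{prop:classical}. The category of matrix factorizations is equivalent to its opposite: dualize, and negate one of the two maps.
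\end{proof}

\appendix
\section{Classical matrix factorizations}

The following is a form of the Koszul duality in \cite{AB,Isik,BW}. We include the argument because we allow integer coefficients, and because our monomials need not form a regular sequence.

\begin{proposition}\label{prop:classical}
Let $\kk$ be $\ZZ$ or a field, and let $\Gamma\subset\mathbb G_m^N$ be the subgroup scheme on which $m_1,\dots,m_N$ agree. Then $\MF_\kk(m_1,\dots,m_N)\cong\mf^\Gamma(\mathbb A^N,\sum m_j)$.
\end{proposition}

\begin{proof}
Let $R=\kk[x_1,\dots,x_N]$. Adjoin variables $\beta_j$ of weight $-d_j$ and cohomological degree $2$. The character group of $\Gamma$ is $(\ZZ^N\oplus2\ZZ)/\langle\deg\beta_j\rangle$. So setting all $\beta_j=1$ identifies graded factorizations of $\sum\beta_jm_j$ over $R[\beta^{\pm1}]$ with $\Gamma$-equivariant factorizations of $\sum m_j$. As the ring is regular, we may work in the absolute derived category of finitely generated factorizations \cite[\S3.6]{Pos}.

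An object of $\Coh(\ZZ^N)$ is represented by a dg module $M$ over the Koszul algebra $K\otimes R=R[\epsilon_1,\dots,\epsilon_N]$, $d\epsilon_j=m_j$, which is finite and free over $R$. Send it to the factorization $(M[\beta^{\pm1}],\,d+\sum\beta_j\epsilon_j)$. The standard resolution of the diagonal \cite[\S\S2--3]{AB} gives
\[
\Hom_{\Coh}(M,M')=\Big(\Hom_R(M,M')[\beta],\ d+\sum\beta_j[\epsilon_j,-]\Big)_{\text{weight }0},
\]
and the variables $\beta_j$ act, up to sign, by the transformations of \S\ref{sec:mf}. By \eqref{eq:tate}, our functor descends to a fully faithful functor on $\MF(A)$.

Let $X$ be a finite free factorization. Differentiating $d_X^2=\sum\beta_jm_j$ with respect to $\beta_j$ shows that $m_j$ is null-homotopic on $X$. So $X$ is a summand of its tensor product with the Koszul complex of $m_1,\dots,m_N$. The homology of that complex is filtered by modules $\cO_I(q)\otimes Q$, where $I$ is a cover and $Q$ is a finitely generated $\kk$-module. Hence $X$ lies in the thick subcategory generated by the objects $X\otimes_R\cO_I(q)$.

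Each of these is a finitely generated dg module over the regular graded ring $\cO_I[\beta^{\pm1}]$, on which the potential vanishes. It is therefore built from the objects $\cO_I(q')[\beta^{\pm1}]$, which are in the image of our functor.
\end{proof}

\begin{thebibliography}{FLTZ}
\small
\bibitem[Ab]{Ab} M. Abouzaid, \emph{Homogeneous coordinate rings and mirror symmetry for toric varieties}, Geom. Topol. 10 (2006).
\bibitem[AAK]{AAK} M. Abouzaid, D. Auroux, L. Katzarkov, \emph{Lagrangian fibrations on blowups of toric varieties and mirror symmetry for hypersurfaces}, Publ. Math. IH\'ES 123 (2016).
\bibitem[Abr]{Abreu} M. Abreu, \emph{K\"ahler geometry of toric manifolds in symplectic coordinates}, Fields Inst. Commun. 35 (2003).
\bibitem[AB]{AB} L. Avramov, R.-O. Buchweitz, \emph{Homological algebra modulo a regular sequence with special attention to codimension two}, J. Algebra 230 (2000).
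\bibitem[BaH]{BaiHu} Q. Bai, Y. Hu, \emph{Toric mirror symmetry for homotopy theorists}, arXiv:2501.06649.
\bibitem[BH]{BH} P. Berglund, T. H\"ubsch, \emph{A generalized construction of mirror manifolds}, Nuclear Phys. B 393 (1993).
\bibitem[BP]{BP} N. Berkouk, F. Petit, \emph{Ephemeral persistence modules and distance comparison}, Algebr. Geom. Topol. 21 (2021).
\bibitem[BW]{BW} J. Burke, M. Walker, \emph{Matrix factorizations in higher codimension}, Trans. Amer. Math. Soc. 367 (2015).
\bibitem[CCJ]{CCJ} C.-H. Cho, D. Choa, W. Jeong, \emph{Fukaya category for Landau--Ginzburg orbifolds}, arXiv:2010.09198.
\bibitem[Con]{Con} C. Conley, \emph{Isolated invariant sets and the Morse index}, CBMS 38, Amer. Math. Soc., 1978.
\bibitem[DK]{DK} T. Dyckerhoff, M. Kapranov, \emph{Triangulated surfaces in triangulated categories}, J. Eur. Math. Soc. 20 (2018).
\bibitem[FLTZ]{FLTZ} B. Fang, C.-C. M. Liu, D. Treumann, E. Zaslow, \emph{A categorification of Morelli's theorem}, Invent. Math. 186 (2011).
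\bibitem[Gam]{Gam} B. Gammage, \emph{Mirror symmetry for Berglund--H\"ubsch Milnor fibers}, arXiv:2010.15570.
\bibitem[GS]{GS} B. Gammage, V. Shende, \emph{Mirror symmetry for very affine hypersurfaces}, arXiv:1707.02959.
\bibitem[GPS]{GPS} S. Ganatra, J. Pardon, V. Shende, \emph{Microlocal Morse theory of wrapped Fukaya categories}, Ann. of Math. 199 (2024).
\bibitem[Gao]{Gao} H. Gao, \emph{Radon transform for sheaves}, arXiv:1712.06453.
\bibitem[Gui]{Gui} S. Guillermou, \emph{Sheaves and symplectic geometry of cotangent bundles}, arXiv:1905.07341.
\bibitem[GKS]{GKS} S. Guillermou, M. Kashiwara, P. Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. 161 (2012).
\bibitem[GV]{GV} S. Guillermou, C. Viterbo, \emph{The singular support of sheaves is $\gamma$-coisotropic}, Geom. Funct. Anal. 34 (2024).
\bibitem[Hab]{Hab} M. Habermann, \emph{Homological mirror symmetry for invertible polynomials in two variables}, arXiv:2003.01106.
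\bibitem[Is]{Isik} M. U. Isik, \emph{Equivalence of the derived category of a variety with a singularity category}, Int. Math. Res. Not. (2013).
\bibitem[Je]{Jeffs} M. Jeffs, \emph{Mirror symmetry and Fukaya categories of singular hypersurfaces}, arXiv:2012.09764.
\bibitem[Jin]{Jin} X. Jin, \emph{Microlocal sheaf categories and the $J$-homomorphism}, arXiv:2004.14270.
\bibitem[KS]{KS} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.
\bibitem[KL1]{KL1} C. Kuo, W. Li, \emph{Spherical adjunction and Serre functor from microlocalization}, arXiv:2210.06643.
\bibitem[KL2]{KL2} C. Kuo, W. Li, \emph{Duality and kernels in microlocal geometry}, arXiv:2405.15211.
\bibitem[LU1]{LU1} Y. Lekili, K. Ueda, \emph{Homological mirror symmetry for Milnor fibers via moduli of $A_\infty$-structures}, arXiv:1806.04345.
\bibitem[LU2]{LU2} Y. Lekili, K. Ueda, \emph{Homological mirror symmetry for Milnor fibers of simple singularities}, arXiv:2004.07374.
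\bibitem[Li]{Li} W. Li, \emph{Lagrangian cobordism functor in microlocal sheaf theory I}, arXiv:2108.10914.
\bibitem[LNS]{LNS} W. Li, D. Nadler, V. Shende, \emph{Microsheaf composition of Lagrangian correspondences}, arXiv:2511.19814.
\bibitem[Lur]{Lur} J. Lurie, \emph{Rotation invariance in algebraic $K$-theory}, preprint, 2015.
\bibitem[N1]{N1} D. Nadler, \emph{Mirror symmetry for the Landau--Ginzburg A-model $M=\CC^n$, $W=z_1\cdots z_n$}, arXiv:1601.02977.
\bibitem[N2]{N2} D. Nadler, \emph{Wrapped microlocal sheaves on pairs of pants}, arXiv:1604.00114.
\bibitem[NS]{NS} D. Nadler, V. Shende, \emph{Sheaf quantization in Weinstein symplectic manifolds}, arXiv:2007.10154.
\bibitem[Pos]{Pos} L. Positselski, \emph{Two kinds of derived categories, Koszul duality, and comodule-contramodule correspondence}, Mem. Amer. Math. Soc. 212 (2011).
\bibitem[RS]{RS} M. Robalo, P. Schapira, \emph{A lemma for microlocal sheaf theory in the $\infty$-categorical setting}, Publ. Res. Inst. Math. Sci. 54 (2018).
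\bibitem[Tam]{Tam} D. Tamarkin, \emph{Microlocal condition for non-displaceability}, arXiv:0809.1584.
\bibitem[Va]{Va} D. Vaintrob, \emph{Coherent-constructible correspondences and log-perfectoid mirror symmetry for the torus}, preprint.
\bibitem[Wil]{Wil} F. W. Wilson, \emph{Smoothing derivatives of functions and applications}, Trans. Amer. Math. Soc. 139 (1969).
\bibitem[Z1]{Z1} P. Zhou, \emph{Lagrangian skeleta of hypersurfaces in $(\CC^*)^n$}, Selecta Math. 26 (2020).
\bibitem[Z2]{Z2} P. Zhou, \emph{Twisted polytope sheaves and coherent-constructible correspondence for toric varieties}, Selecta Math. 25 (2019).
\end{thebibliography}

\end{document}
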